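\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\title{Optimal Dynamic Auctions with Many Buyers:\\ Virtual Values, a PTAS, and No FPTAS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A seller offers one item in each of $T$ periods to $k$ buyers with independent values, subject to dynamic incentive compatibility and ex-post individual rationality. Mirrokni, Paes Leme, Tang and Zuo described the optimal \emph{bank account} mechanism by virtual values and gave an approximation scheme for a constant number of buyers.

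We remove both restrictions, for arbitrary finitely supported priors. We characterize all optimal dynamic auctions by one family of virtual values, and we give a Polynomial Time Approximation Scheme (PTAS) for any number of buyers and periods. We also show that with just two buyers there is no Fully Polynomial Time Approximation Scheme (FPTAS) unless $\mathsf P=\mathsf{PSPACE}$. This is consistent with the earlier algorithm because, contrary to the lemma on which that work relies, bank account mechanisms are not revenue optimal for two buyers.
\end{abstract}

\section{Introduction}

A seller who meets the same buyers repeatedly can earn far more by linking her auctions than by optimizing each one. This holds even if values are independent over time and no buyer may ever end up with negative utility \cite{PPPR}. The best way to link them solves a linear program whose size is exponential in both the number of buyers and the number of periods. We ask what its solutions look like and how well they can be computed.

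The case of one buyer is well understood. Ashlagi, Daskalakis and Haghpanah \cite{ADH} and Mirrokni, Paes Leme, Tang and Zuo \cite{MPTZ16} show that a single number summarizes the history, and both obtain an FPTAS. For arbitrarily many buyers, the efficient mechanisms we know of lose a constant factor, such as the $1/5$-approximation of \cite{MPTZ20}.

The closest work is \cite{MPTZ19}. It studies bank account mechanisms, which keep one balance per buyer. It describes the optimal ones as ironed virtual welfare maximizers, and it gives an FPTAS for constant $k$ by a dynamic program with one dimension per buyer. These results are transferred to all dynamic auctions by its Lemma~2.1, which asserts that bank accounts lose no revenue. That lemma fails for two buyers and two periods (Proposition~\ref{prop:bank}), so we cannot build on it.

In this paper we work with all dynamic auctions and prove the following.
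\begin{itemize}
\item Every optimal auction maximizes the same ironed virtual welfare. Together with explicit tightness conditions, this characterizes optimality (Theorem~\ref{thm:formal}).
\item For every fixed $\eps>0$, an auction with revenue at least $(1-\eps)\OPT$ can be run in time polynomial in the whole input, including $k$ and $T$. It satisfies the incentive and participation constraints exactly (Theorem~\ref{thm:ptas}).
\item For every $k\ge2$, the running time cannot also be polynomial in $1/\eps$ unless $\mathsf{PSPACE}$ collapses (Theorem~\ref{thm:hard}).
\end{itemize}
So the problem always has a PTAS, and, barring that collapse, it has an FPTAS exactly when there is one buyer. Our scheme is not practical: when $k$ is unbounded, its exponent is a tower in $1/\eps$. We use the incentive constraint of \cite{MPTZ19} throughout and make no claim about weaker Bayesian ones.

\paragraph{Techniques}
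The characterization is linear programming duality, in the spirit of \cite{CDW} and its dynamic version \cite{LP}.

The algorithm first restricts each period to a constant expected number of candidate buyers. It then solves the exponential program only at the histories that occur. Recursive evaluation of a first-order method is due, in multistage optimization, to Cetin, Chen and Goldberg \cite{CCG} and Zhang and Jaillet \cite{ZJ}. Their guarantees are additive, which is not enough here, since revenue can be a tiny fraction of welfare. We run logarithmically many rounds of multiplicative weights \cite{PST}, and keep the branching constant by rejection sampling, as in boosting by filtering \cite{Freund}. A feedback rule then absorbs the errors.

The hardness proof simulates the interactive proof for $\mathsf{PSPACE}$ \cite{Shamir,Shen}. Interactive proofs also underlie the hardness of online matching \cite{PPSW} and of no-signaling games \cite{IKM}. The latter suggested our use of the fact that a buyer's expected utility cannot depend on his own values.

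\section{Preliminaries}

Buyer $i\in[k]$ learns his value $v_i^t$ at the start of period $t\in[T]$. The values are independent. Each has at most $m$ possible outcomes, which are nonnegative rationals listed with their probabilities in an input of size $n$. A mechanism maps the reports $v^{1..t}$ to allocation probabilities $x_i^t$ with $\sum_ix_i^t\le1$ and to payments $p_i^t\in\mathbb R$. Reports range over $\mathcal V=[0,\infty)$, as in the envelope argument of \cite{MPTZ19}, and the constraints below are imposed for all values in $\mathcal V$. We write $v_{-i}$ for the whole sequence of the other buyers' values. Algorithms may flip coins of rational bias.

\subsection{Dynamic Incentive Compatibility}
A mechanism is \emph{dynamic incentive compatible} (DIC) if the following holds for all $i$ and $t$, all earlier reports, and all past, present and future reports of the other buyers. Reporting $v_i^t$ truthfully maximizes buyer $i$'s current utility plus his expected future utility. The expectation is over his own future values, reported truthfully.

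\subsection{Ex-Post Individual Rationality}
A mechanism is \emph{ex-post individually rational} (eP-IR) if $U_i:=\sum_t(v_i^tx_i^t-p_i^t)\ge0$ for all values. $\OPT$ is the largest expected revenue of a DIC and eP-IR mechanism.

\subsection{Credit Mechanisms}
A \emph{line} of buyer $i$ in period $t$ is a tuple $(v^{1..t-1},v_{-i}^t)$ of supported values. It records everything seen so far except $v_i^t$. An \emph{allocation rule} assigns to each line a nondecreasing function $x_i^t:\mathcal V\to[0,1]$, with total allocation at most $1$ at every supported history. The \emph{rent} and the \emph{mean rent} are
\[
u_i^t=\int_0^{v_i^t}x_i^t(s)\,ds,\qquad \bar u_i^t=\E_{v_i^t}[u_i^t].
\]
A \emph{credit} $\xi_i^t\ge0$ is a function of $v_{-i}^{1..t}$. The pair $(x,\xi)$ is \emph{solvent} if on every line
\[
B_i^t:=\sum_{\tau\le t}(\xi_i^\tau-\bar u_i^\tau)+\sum_{\tau<t}u_i^\tau\ \ge\ 0 .
\]
Its revenue is $\Rev(x,\xi)=\E\sum_{i,t}(v_i^tx_i^t-\xi_i^t)$. The next lemma adapts the accounting of \cite{ADH,MPTZ16}. Proofs omitted from the text are in Appendix~\ref{app}.

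\begin{lemma}\label{lem:normal}
(a) A DIC mechanism induces an allocation rule, and on supported histories
\begin{equation}\label{eq:U}
U_i=A_i(v_{-i})+\sum_t(u_i^t-\bar u_i^t),\qquad\text{where } A_i=\E[U_i\mid v_{-i}].
\end{equation}
Setting $x$ to zero below the lowest supported values does not affect this identity.

(b) Suppose $x$ is zero there, and some functions $A_i(v_{-i})$ make the right side of \eqref{eq:U} nonnegative on supported histories. Then $x$ is solvent for credits with $\sum_t\xi_i^t\le A_i$, where each $\xi_i^t$ is at most the largest value of $\bar u_i^t$.

(c) Every solvent pair is implemented, with revenue $\Rev(x,\xi)$, by a DIC and eP-IR mechanism that charges $p_i^t=v_i^tx_i^t-u_i^t+\bar u_i^t-\xi_i^t$.
\end{lemma}

In a bank account mechanism, the expected utility of period $t$ may depend on $v_{-i}^t$ but not on the balances \cite[condition BI]{MPTZ19}. Hence $A_i$ is a sum of one function per period. Our credits have no such restriction.

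\section{The Structure of Optimal Dynamic Auctions}

\begin{theorem}[Informal]
All optimal dynamic auctions maximize the same ironed virtual welfare in every period.
\end{theorem}

\subsection{Duality, virtual values, and ironing}
Fix a line. Let $s_1<s_2<\cdots$ be the buyer's supported values, with probabilities $f_j$ and gaps $\Delta_j=s_{j+1}-s_j$. Let $x_j=x(s_j)$, and let $y_j$ be the mean of $x$ on $(s_j,s_{j+1})$. By Lemma~\ref{lem:normal}, $\OPT$ is the value of the linear program
\begin{equation}\label{eq:primal}
\max\ \E\Big[\sum_{i,t}v_i^tx_i^t-\sum_iA_i\Big]\quad\text{s.t.}\quad x_j\le y_j\le x_{j+1},\quad A_i+\sum_t(u_i^t-\bar u_i^t)\ge0,
\end{equation}
over feasible allocations $x$ and free variables $y$ and $A$.

A \emph{dual system} consists of functions $L_i(v^{1..T})\ge0$ with $\E[L_i\mid v_{-i}]=1$, and numbers $\eta_j\ge0$ for each gap of each line. Let $L_i^t=\E[L_i\mid v^{1..t}]$. On a line of buyer $i$ in period $t$, define
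\begin{gather*}
\Gamma_j=\sum_{l>j}f_l\Big(L_i^t(s_l)-\E_{v_i^t}L_i^t\Big),\\
\phi(s_j)=s_j+\frac{\Delta_{j-1}\Gamma_{j-1}^+-\Delta_j\Gamma_j^-}{f_j},\qquad
\tilde\phi(s_j)=\phi(s_j)+\frac{\eta_{j-1}-\eta_j}{f_j}.
\end{gather*}
Here $\Gamma^\pm=\max(\pm\Gamma,0)$, and terms for nonexistent gaps are zero. We call $\phi$ the \emph{virtual value} and $\tilde\phi$ the \emph{ironed virtual value}.

If $T=1$ and $L_i$ is concentrated on $s_1$, then $\phi$ is Myerson's virtual value \cite{Myerson}. In the formula of \cite{MPTZ19}, the marginal value of the balance enters at the buyer's own value and through its mean. A sum over higher values appears here because allocating to one type raises the rent of all higher types.

\begin{theorem}[Formal]\label{thm:formal}
$\OPT=\min\E\sum_t\max(0,\max_i\tilde\phi_i^t)$, where the minimum is over dual systems. Fix a minimizer. A DIC and eP-IR mechanism is optimal if and only if, on supported histories:
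\begin{itemize}
\item its allocation maximizes $\sum_i\tilde\phi_i^tx_i^t$ in every period;
\item $y_j=x_j$ if $\Gamma_j<0$, $\ y_j=x_{j+1}$ if $\Gamma_j>0$, and $x_j=x_{j+1}$ if $\eta_j>0$;
\item $U_i=0$ whenever $L_i>0$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{eq:U}, $\E U_i=\E[L_iA_i]=\E[L_iU_i]-\sum_t\E[L_i(u_i^t-\bar u_i^t)]$. Conditional on a line, the expectation of $L_i(u_i^t-\bar u_i^t)$ is $\sum_j\Delta_j\Gamma_jy_j$. Put $\eta_j^\pm=\eta_j+\Delta_j\Gamma_j^\pm$, so that $\Delta_j\Gamma_j=\eta_j^+-\eta_j^-$. Then the revenue of any DIC mechanism is
\begin{equation}\label{eq:identity}
\E\sum_{i,t}\tilde\phi_i^tx_i^t-\sum_i\E[L_iU_i]-\E\sum_{i,t,j}\big[\eta_j^-(y_j-x_j)+\eta_j^+(x_{j+1}-y_j)\big].
\end{equation}
This gives the upper bound on $\OPT$, with equality exactly under the three conditions.

It remains to show that the bound is attained. Dualize the displayed constraints of \eqref{eq:primal}, with multipliers $\eta^-,\eta^+,L$ scaled by the probabilities of their histories. The Lagrangian is bounded in $A$ and $y$ exactly when $\E[L_i\mid v_{-i}]=1$ and $\eta_j^+-\eta_j^-=\Delta_j\Gamma_j$. Its maximum over $x$ is then the stated expression. Strong duality finishes the proof.
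\end{proof}

\subsection{Bank accounts are not optimal}

\begin{proposition}\label{prop:bank}
For some instance with $k=T=2$, every bank account mechanism has revenue at most $\frac{51}{52}\OPT$.
\end{proposition}

\begin{proof}
Let $v_1^1\in\{2,3\}$, $v_1^2\in\{4,6\}$ and $v_2^2\in\{2,3\}$ be uniform, and let $v_2^1=0$. Let buyer 1 choose between the price sequences $(2,6)$ and $(3,4)$. If he declines the second item, sell it to buyer 2 at price $2$. Type $2$ picks the first sequence and type $3$ the second, so the revenue is $13/2$.

Take $L_1=4\cdot\one[v_1^1=2,v_1^2=4]$, $L_2=2\cdot\one[v_2^2=2]$ and $\eta=0$. Buyer 1's virtual values are $(1,3)$ in period 1. In period 2 they are $(0,6)$ if $v_1^1=2$, and $(4,6)$ otherwise. Buyer 2's are $(1,3)$ in period 2. The dual bound is $13/2$, so $\OPT=13/2$.

Now take a bank account mechanism. Write $w=(v_1^1,v_1^2)$, and let $X(s,w)$ be buyer 2's second allocation at value $s$. By \eqref{eq:U},
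\[
\tfrac12X(2,w)\le A_2(w)\le U_2(2,w)+\tfrac12X(3,w).
\]
We compare \eqref{eq:identity} with $13/2$. At $w=(2,4)$ it loses at least $(1-X^*)/8$, where $X^*=X(2,(2,4))$. At each $w\in\{(2,6),(3,4)\}$ it loses at least $U_2(2,w)/4+X(3,w)/8\ge A_2(w)/4$. Since $A_2$ is a sum of one function per period,
\[
A_2(2,6)+A_2(3,4)=A_2(2,4)+A_2(3,6)\ge X^*/2.
\]
The total loss is therefore at least $1/8$.
\end{proof}

\section{An Approximation Scheme for Any Number of Buyers}

\begin{theorem}\label{thm:ptas}
For every $\eps>0$ and all $k$ and $T$, there is a lottery over DIC and eP-IR mechanisms with expected revenue at least $(1-\eps)\OPT$. Its allocations and payments are computed online in expected time $n^{c(\eps)}$, where $c$ depends only on $\eps$. In the same time, $\OPT$ can be estimated within a factor $1\pm\eps$ with high probability. The exponent can also be taken to be $\poly(k/\eps)$.
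\end{theorem}

We first outline the algorithm. It (i) keeps few candidates per period, (ii) writes a linear program whose small errors cost little revenue, (iii) computes entries of an approximate solution on demand, and (iv) turns them into a solvent pair. We assume that $1/\eps$ is a large integer, and we prove a loss of $O(\eps)\OPT$.

\subsection{Shortlists}
In period $t$, order the pairs $(i,s)$ with $s$ supported by decreasing $s$, breaking ties by index. Give each pair the weight $\Pr[v_i^t=s]$. Let $\Top^t(r)$ be the longest prefix of weight at most $r$. Let $\theta^t(r)$ be the first value left out, or $0$ if there is none.

A \emph{shortlist} of size $r\ge4$ consists of sets $K^t\supseteq\Top^t(4)$ of weight at most $r$, each upward closed for every buyer. Buyer $i$ is a \emph{member} if $(i,v_i^t)\in K^t$, and he \emph{leads} if he is the first member in the order. Let $N^t$ be the number of members. A line is \emph{crowded} if at least $r'$ other buyers are members, for a parameter $r'$.

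The \emph{leader offer} sells to buyer $i$ exactly when he leads. Its price $\lambda_i^t$ is the largest of the other members' values, his own supported values outside $K^t$, and $0$. Dropping the index $i$, put
\[
h^t=v^t\one[\text{member}],\quad \mu^t=\E h^t,\quad W^t=\sum_{\tau\ge t}\mu^\tau,\quad \hat h^t=\min(h^t,W^{t+1}),\quad z^t=\min(h^t,\lambda^t).
\]
The leader offer yields rent $h^t-z^t$. So its mean rent is at most $\mu^t$, and its welfare is at least $h^t-z^t$. Leader offers to different buyers never conflict.

\begin{lemma}\label{lem:small}
We have $\sum_t\theta^t(4)\le2\OPT$ and $\sum_iW_i^1\le km\OPT$. Both $Z:=\E\sum_{i,t}z_i^t$ and $\E\sum_{i,t}\hat h_i^t$ are $O(r)\OPT$. Finally, $\E\sum_{i,t}z_i^t\one[\text{crowded}]=O(r^2/r')\OPT$.
\end{lemma}

The next lemma repairs a pair that is nearly solvent. Given numbers $\theta^t\ge0$, write $\Rev_\theta(x,\xi)=\E\sum_{i,t}\big((v_i^t-\theta^t)x_i^t-\xi_i^t\big)$.

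\begin{lemma}[Repair]\label{lem:repair}
Suppose $x$ serves a non-member only when his value is at most $\theta^t$. Suppose $B_i^t+\sum_{\tau\le t}g_i^\tau\ge0$ for some \emph{gifts} $g_i^t\ge0$ that are functions of the line, and let $G=\E\sum_{i,t}g_i^t$. For every $\gamma\in(0,1)$, there is a solvent pair $(x',\xi')$, computable online, with
\[
\Rev_\theta(x',\xi')\ge(1-\gamma)\Rev_\theta(x,\xi)-2G/\gamma-\gamma\Big(Z+\sum\nolimits_t\theta^t\Big).
\]
On each line, $x'$ is a combination of $x$ and the leader offer, with coefficients determined by the gifts so far.
\end{lemma}

\begin{lemma}[Few candidates]\label{lem:few}
One can compute in polynomial time a shortlist of size $r=r(\eps)$ such that some solvent pair serving only members has revenue $(1-O(\eps))\OPT$.
\end{lemma}

Fix this shortlist. For the exponent $\poly(k/\eps)$, take all pairs instead, with $r=\max(k,4)$.

\subsection{Formalizing the program}
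Each buyer has the following variables:
\begin{itemize}
\item for each line, a lottery over the offers ``buy at price $s$ if $v\ge s$'' and ``buy at price $s$ if $v>s$'', where $s$ is supported and only members buy; it determines $x^t,u^t,\bar u^t$;
\item for each line, a balance $a^t\in[0,W^{t+1}]$ and a burnt amount $\omega^t\in[0,2\mu^t]$;
\item for each history $v^{1..t}$, a retained rent $\kappa^t\in[0,\hat h^t]$;
\item for each $v_{-i}^{1..t}$, a credit $\xi^t\in[0,\mu^t]$.
\end{itemize}
With $\kappa^0=0$ and $E^0=0$, define the bookkeeping error
\[
E^t=\sum_{\tau\le t}(\kappa^{\tau-1}+\xi^\tau-\bar u^\tau-\omega^\tau)-a^t .
\]
We maximize $\E\sum_{i,t}(v_i^tx_i^t-u_i^t+\kappa_i^t-\omega_i^t)$. Each line has the constraints below. Beside each is its \emph{width}, an upper bound on the sum of the absolute values of its terms.
\begin{align*}
&\text{(F)}\quad \textstyle\sum_jx_j^t\le1&&\text{for each supported }v_i^t,&&1+N^t;\\
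&\text{(R)}\quad \kappa^t\le u^t&&\text{for each supported }v_i^t,&&2h^t;\\
&\text{(B)}\quad E^t-E^s=0&&\text{for each }0\le s<t,&&6W^{s+1}+\textstyle\sum_{s\le\tau<t}\hat h^\tau .
\end{align*}
Constraints of width zero are omitted. The redundancy in (B) is deliberate: it makes the errors shrink with the value that remains to be sold. Let $\LP$ be the optimum.

\begin{lemma}\label{lem:lp}
$\LP$ is at least the revenue of any solvent pair that serves only members.
\end{lemma}

\subsection{Solving the program locally}

\begin{lemma}[Local solver]\label{lem:solver}
Consider maximizing $c(w)=\sum_jc_j(w_j)$ subject to $\sum_jM_{ej}(w_j)\le b_e$ for all rows $e$. Each $w_j$ is a lottery over an ordered set of size $\poly(n)$, and functions are extended to lotteries by expectation. Let the program be feasible with optimum $\LP$. Assume:
\begin{itemize}
\item each $M_{ej}$ is monotone, and $|b_e|+\sum_j\alpha_{ej}\le1$, where $\alpha_{ej}=\max|M_{ej}|$;
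\item $|c|\le\Lambda$, and the rows have weights $\nu_e\ge0$ with $\sum_e\nu_e\le1$;
\item in time $\poly(n)$ one can list a row, evaluate $c_j$, compute $\sum_e\nu_e\alpha_{ej}$, and sample $e$ with probability proportional to $\nu_e\alpha_{ej}$.
\end{itemize}
Then for $\delta,\zeta\in(0,\frac12)$ there is a random table $\hat w$ with independent entries, each sampled in expected time $\poly(n)\,\zeta^{-\poly(1/\delta)}$, such that
\[
\E c(\hat w)\ge\LP-\zeta\Lambda,\qquad \E\,\nu\{e:\ \hat w\text{ violates }e\text{ by more than }\delta\}\le\zeta .
\]
\end{lemma}

Our program has this form with $\Lambda=2\sum_iW_i^1$. Order the offers by price, treat each interval variable as a lottery over its endpoints, split the equations into two inequalities, and divide each row by its width.

Give a row of type (F) or (R) on line $\ell$ the weight $\Pr[\ell]/n_1$. Give a row of type (B) this weight times $\text{width}/W^{s+1}$, a factor in $[6,T+6]$. The weights sum to at most $1$ for some $n_1=\poly(n)$.

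A variable occurs in polynomially many rows of types (F) and (R). For fixed $s$ and $t$, its rows of type (B) are indexed by the lines extending its own index, and $\nu_e\alpha_{ej}$ is proportional to the probability of the line. So the required sums are explicit, and sampling amounts to drawing the missing values.

\subsection{From the table to an auction}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
Set $\gamma=\eps/r$, $r'=\lceil r^3/\eps^2\rceil$, $\delta=\gamma/(r'+1)$ and $\zeta=\eps/(n_1km(T+9))$. Fix a table from Lemma~\ref{lem:solver}, and let $x,u,\kappa,\dots$ denote its entries. A line is \emph{good} if all its constraints hold up to $\delta$ times their widths, and \emph{bad} otherwise.

\emph{Feedback rule.} For each buyer put $d^0=0$. Let $\sigma^t$ be the point of $[-\gamma\mu^t,\gamma\mu^t]$ nearest to $d^{t-1}+E^t-E^{t-1}$, and let $d^t=E^t-\sum_{\tau\le t}\sigma^\tau$. Both are functions of the line. On a good line,
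\begin{equation}\label{eq:control}
|d^t|\le6\delta W^{t+1}+\delta\sum_{\tau<t}\hat h^\tau .
\end{equation}
Indeed, suppose $d^t>0$, and let $s<t$ be the last time with $d^s\le0$. Then $\sigma^\tau=\gamma\mu^\tau$ for $s<\tau\le t$. Hence $d^t\le E^t-E^s-\gamma(W^{s+1}-W^{t+1})$, and (B) together with $6\delta\le\gamma$ gives the bound. The case $d^t<0$ is symmetric.

\emph{Provisional auction.} Before a buyer's first bad line, give him the table's allocation, multiplied on crowded lines by that of the leader offer. Add the leader offer with probability $2\gamma+\sigma^t/\mu^t\in[\gamma,3\gamma]$, reading $0/0$ as $0$. From his first bad line on, give him nothing. His credits are the $\xi^t$, plus $2\gamma W^1$ in period 1.

If $N^t>r'$, only the leader is served. Otherwise, if anyone is served, (F) bounds the table's total by $1+\delta(r'+1)$. In both cases the total allocation is at most $1+4\gamma$.

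\emph{Solvency.} On a good line, the provisional mean rent is at most $\bar u^t+2\gamma\mu^t+\sigma^t$. By (R) and $\gamma\ge3\delta$, the provisional rent is at least
\[
\kappa^t-2\delta h^t-z^t\one[\text{crowded}]+3\delta(h^t-z^t)=\kappa^t+\delta h^t-g^{t+1},
\]
where $g^{t+1}:=(3\delta+\one[\text{crowded}])z^t$. So before the first bad line,
\[
B^t+\sum_{\tau\le t}g^\tau\ \ge\ 2\gamma W^{t+1}+d^t+\delta\sum_{\tau<t}h^\tau\ \ge\ 0
\]
by \eqref{eq:control}. Afterwards $B^t$ does not decrease. By Lemma~\ref{lem:small}, these gifts have $G/\gamma=O(\eps)\OPT$.

\emph{Revenue.} First ignore the stopping at bad lines. Welfare minus credits is then at least
\[
\E\sum_{i,t}(v_i^tx_i^t-\xi_i^t+\sigma_i^t)-3\gamma Z-\E\sum_{i,t}z_i^t\one[\text{crowded}].
\]
Since $a^T=\kappa^T=0$, we have $\sum_t\sigma^t=\sum_t(\kappa^t+\xi^t-\bar u^t-\omega^t)-d^T$. So this bound equals $c(\hat w)-\E\sum_id_i^T-O(\eps)\OPT$.

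If the last line is good, then $d^T\le\delta\sum_t\hat h^t$, which costs $O(\eps)\OPT$ in total. In any case $|d^T|\le(T+7)W^1$. Stopping a buyer loses expected welfare at most $2W^1$, conditional on the line at which he stops. The expected number of bad lines met, over the table and the values, is at most $n_1\zeta$. By the choice of $\zeta$, bad lines also cost $O(\eps)\OPT$.

Finally, divide allocations, credits and gifts by $1+4\gamma$, and apply Lemma~\ref{lem:repair} with $\theta=0$. Every table yields a solvent pair, which Lemma~\ref{lem:normal}(c) implements. By Lemmas~\ref{lem:few} and~\ref{lem:lp}, the expected revenue is $(1-O(\eps))\OPT$.

A run reads polynomially many entries of the table. These are independent, so each can be sampled when first needed and then stored. This gives the time bound. To estimate $\OPT$, average $\sum_{i,t}(\E_{v_i^t}[v_i^tx_i^t]-\xi_i^t)$ for the final pair over polynomially many simulated runs. This quantity is bounded in absolute value by $O(km)\OPT$.
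\end{proof}

\section{Hardness with Two Buyers}

\begin{theorem}\label{thm:hard}
For every $k\ge2$, it is $\mathsf{PSPACE}$-hard to approximate $\OPT$ within a factor $1\pm n^{-c}$, for some constant $c$. Unless $\mathsf{BPP}=\mathsf{PSPACE}$, no randomized auction that is DIC, eP-IR and $(1-\eps)$-optimal can be run in time $\poly(n,1/\eps)$.
\end{theorem}

It suffices to take $k=2$, since further buyers can have value $0$. The notation of this section is local to it.

\subsection{Two preliminary reductions}
An \emph{online system} has real variables $z_1,\dots,z_{N-1}$. Some are independent fair bits, called coins. The others are chosen by a player who knows only the earlier coins. Each constraint $e$ has the form $\sum_{t\in S_e}z_t\le b_e$ or $\sum_{t\in S_e}z_t\ge b_e$, with $|S_e|\le3$ and $b_e\in\{0,1\}$. The constraints include $0\le z_t\le1$.

\begin{lemma}\label{lem:online}
It is $\mathsf{PSPACE}$-hard to distinguish systems in which some strategy always satisfies all constraints from systems in which every strategy has expected total violation at least $1/\poly(N)$.
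\end{lemma}

A \emph{surcharged instance} is a two-buyer instance together with numbers $c_i^t\ge0$ and $\underline A\ge0$. A \emph{solution} is an allocation rule with functions $A_i(v_{-i})$ such that $A_2\ge\underline A$ and, on supported histories,
\[
A_i\ \ge\ \sum_t\big(\bar u_i^t-u_i^t+c_i^t\,x_i^t(\text{highest supported value})\big).
\]
We call the summand the \emph{cost} of period $t$. The value of a solution is $\E[\sum_{i,t}v_i^tx_i^t-A_1-A_2]$, and $\mathrm{VAL}$ is the largest value.

\begin{lemma}\label{lem:surcharge}
Let $M\ge2$ bound $\underline A$, the values, the surcharges and the number of periods. For $\delta\in(0,1)$, one can construct in polynomial time an ordinary instance with values $O(M/\delta)$, and a number $C_0$, such that $\OPT=C_0+\mathrm{VAL}\pm O(\delta M^4)$. A mechanism of revenue $R$ restricts to a solution of value at least $R-C_0-O(\delta M^4)$, provided $\delta M$ is sufficiently small and $R\ge\OPT-1$.
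\end{lemma}

\subsection{The instance}
The player's choices will be allocations to buyer 1. Buyer 1's own values secretly select a set $S$ of variables, and buyer 2's balance adds them up. Occasional alarms make it unprofitable for the choices to depend on $S$.

Take an online system with $N\ge2$. Add the two trivial constraints with $S_e=\emptyset$ and $b_e=0$, and call the resulting set of constraints $\mathcal E$. Put
\[
q=\frac1{2N},\quad p_t=(1-q)^{t-1},\quad p=(1-q)^N\ge\frac12,\quad \alpha_t=\frac p{2p_t}\in\Big[\frac14,\frac12\Big],\quad \kappa=\frac q{128}.
\]
For $t<N$ define the label $\lambda_t=(N+4)(t+N^4t^2+N^8t^3+N^{12})$, and let $\lambda(S)=\sum_{t\in S}\lambda_t$. This sum determines $|S|$ and the first three power sums of $S$. Hence $|\lambda(S)-\lambda(S_e)|\ge N+4$ whenever $S\ne S_e$. Let $\beta=1/(4\sum_t(\lambda_t+1))$.

Let $\psi_e(r)$ be $(r-\lambda(S_e)-b_e)^+$ or $(\lambda(S_e)+b_e-r)^+$, according as $e$ is an upper or a lower bound. Define
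\[
\Psi(b)=\frac{\kappa\beta}{|\mathcal E|}\sum_e\psi_e\Big(\frac{1/2-b}\beta\Big),\qquad \Omega(b)=\frac b2-\Psi(b)+\Psi(0).
\]
Then $\Psi$ is convex and $\kappa$-Lipschitz, and $\Omega$ is concave with slopes in $(0,1)$.

There is one \emph{slot} for each variable, and a final choice slot $N$. Each slot is followed by an alarm period, and closing periods come last. Unspecified values and surcharges are zero.
\begin{itemize}
\item \emph{Choice slot $t$.} Buyer 1 has value $0$ with probability $q_t$, where $q_t=q$ for $t<N$ and $q_N=0$. Otherwise his value is $1-\alpha_t+\ell_t+\frac1{16(1-q_t)}$. The number $|\ell_t|\le\frac18$ is fixed later. His surcharge is $\frac1{16}$. Buyer 2 has value $1$ and surcharge $1$.
\item \emph{Coin slot $t$.} Buyer 1 has value $0$ with probability $q$, and $2$ otherwise. Buyer 2 has value $1+\beta(1-z_t)$ and surcharge $\beta(\lambda_t+\frac12)\le\frac14$.
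\item \emph{Alarm.} Buyer 2 has value $2(N+1)$ with probability $q$, in which case the alarm \emph{rings}. Otherwise his value is $N+1$.
\item \emph{Closing.} For each linear piece of $\Omega$ on $[0,1]$, of length $c$ and slope $s$, there is a period in which buyer 2 has value $sc$ and surcharge $c$. So the largest closing welfare at total cost $b\in[0,1]$ is $\Omega(b)$.
\end{itemize}
Let $\underline A$ be $Nq(N+1)$ plus the number of choice slots. Let $S$ be the random set of slots in which buyer 1 has value $0$. The \emph{message} $m_t$ is the allocation to his positive type on the current line of choice slot $t$.

In \emph{nominal} play, the highest value wins in coin slots and alarm periods. In choice slots, buyer 1 receives $m_t\one[t\notin S]$ and buyer 2 receives the rest. Once an alarm has rung, $m_t=0$ and buyer 2 receives all closing items. Buyer 1 is given no rent.

Define $z_t$ for choice slots $t<N$ by $m_t=\beta(\lambda_t+z_t)$, and define $z_0$ by $\sum_tm_t=\frac12-\beta z_0$, summing over all choice slots. In nominal play, a coin slot costs buyer 2 exactly $\beta(\lambda_t+z_t)\one[t\in S]$. So if no alarm rings, the part of $\underline A$ left for the closing periods is
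\[
b(S)=\tfrac12-\beta r(S),\qquad r(S)=z_0+\sum_{t\in S}(\lambda_t+z_t).
\]

\begin{lemma}\label{lem:value}
There is a constant $C$, computable in polynomial time, with the following property. For any solution, let $\bar m_t$ be the mean of $m_t$ over buyer 1's values, given the earlier coins and given that no alarm has rung. The value of the solution is at most
\begin{equation}\label{eq:value}
C-p\,\E\Psi(b(S))+\sum_tp_t(1-q_t)\ell_t\E\bar m_t,
\end{equation}
where $b(S)$ is computed from $\bar m$. Conversely, \eqref{eq:value} is attained for any messages $\bar m_t\in[0,1]$ that depend only on earlier coins and keep $b(S)\in[0,1]$.
\end{lemma}

\begin{proof}
Let $Q$ be the event that no alarm rings. Let $D_i$ be buyer $i$'s total cost before closing, and let $U_1=A_1-D_1\ge0$. Note that $\E D_1=\frac1{16}\E\sum_tm_t$.

On $Q$, the closing welfare is at most $\Omega(A_2-D_2)\le\Omega(\underline A-D_2)+A_2-\underline A$. Off $Q$, it is at most $\Omega(1)$. So up to an explicit constant, the value is at most
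\begin{equation}\label{eq:split}
\E\Big[\text{welfare before closing}-\tfrac1{16}\sum_tm_t-\tfrac12\one_QD_2\Big]-\E U_1-\E[\one_Q\Psi(\underline A-D_2)].
\end{equation}
We compare the first expectation with nominal play, period by period, and call the shortfall the \emph{loss}. Suppose first that no alarm has rung.
\begin{itemize}
\item A choice slot contributes $1-\alpha_t+(1-q_t)\ell_tm_t$, minus $1-\alpha_t$ times the expected share that is unsold or given to value $0$. That share is also the deviation of buyer 2's cost from nominal.
\item In a coin slot, buyer 2's two types have effective values in $[\frac34,\frac54]$, against $0$ or $2$ for buyer 1. The loss is at least $\frac38$ times the expected sum, over these two types, of the distance of the allocation from nominal. His cost deviates by at most half that sum.
\item In an alarm period, let $x$ be the allocation to the low type. The loss is at least $(1-\frac32q)(N+1)(1-x)$. If the alarm does not ring, the cost deviates by at most $q(N+1)(1-x)$.
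\end{itemize}
Thus the expected deviation of $D_2$ from nominal on $Q$ is at most twice these losses. As $\Psi$ is $\kappa$-Lipschitz, the losses pay for replacing $D_2$ by its nominal value in the last term of \eqref{eq:split}.

After an alarm has rung, all losses are nonnegative. A choice slot then loses at least $(1-q_t)(\alpha_t-\ell_t)m_t\ge m_t/16$.

It remains to replace $m_t$ by $\bar m_t$. Fix the coins up to slot $t$, with no alarm so far. Let $D^t$ be buyer 1's cost through slot $t$. Let $\Delta_t$ be its maximum minus its mean over his own values, with $\Delta_0=0$.

Suppose the first alarm to ring is the one after slot $t$. This has probability at least $q/2$, independently of the coins. Later costs have nonnegative conditional means, so $A_1\ge\max D^t$. Hence the conditional mean of $U_1+\frac1{16}\sum_{\tau>t}m_\tau$ is at least $\Delta_t$. So $\E U_1$ and the losses after alarms add up to at least $\frac q2\sum_t\E\Delta_t$.

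On the other hand, the mean absolute deviation of $D^t$ is at most $2\Delta_t$. Also, $m_t/16$ is the mean of $D^t-D^{t-1}$ given the line. Therefore
\[
\sum_t\E|m_t-\bar m_t|\le64\sum_t\E\Delta_t,
\]
where the expectations are along histories without alarms. Replacing $m$ by $\bar m$ changes the last term of \eqref{eq:split} by at most $\kappa$ times the left side. Since $64\kappa=q/2$, this is paid for, and \eqref{eq:value} follows.

For the converse, play nominally with $A_1=D_1$ and $A_2=\underline A$. On $Q$, spend $b(S)$ optimally in the closing periods. A ringing alarm gives buyer 2 a rent of $N+1$, which covers all slots and closing periods. So this is a solution, and every inequality above is tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For each $e$ and each $S\ne S_e$, bound $\psi_e(r(S))$ from below by the linear piece of $\psi_e$ that is active at $\lambda(S)$. By convexity this bound always holds. By the separation of labels, it is exact when $z_0=0$ and all $z_t\in[0,1]$. Therefore
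\[
p\,\E_S\Psi(b(S))\ \ge\ \frac{p\kappa\beta}{|\mathcal E|}\sum_e\Pr[S=S_e]\,\psi_e(r(S_e))+H,
\]
where $H$ is affine in the messages and the coins. Its coefficients can be computed by dynamic programming over the polynomially many values of $\lambda(S)$. The coefficient of each message is at most $p\kappa$ in absolute value. Choose $\ell_t$ so that $p_t(1-q_t)\ell_t$ equals the coefficient of $\bar m_t$. Then $|\ell_t|\le2\kappa\le\frac18$, and \eqref{eq:value} is at most
\[
C'-\frac{p\kappa\beta}{|\mathcal E|}\sum_e\Pr[S=S_e]\,\E\psi_e(r(S_e))
\]
for a computable constant $C'$.

If some strategy satisfies the system, use it for the messages and choose $\bar m_N\in[\frac14,\frac12]$ to make $z_0=0$. Then $b(S)\in[\frac14,\frac12]$, and $\mathrm{VAL}=C'$.

In general $\Pr[S=S_e]\ge q^3/2$. The violation of $e$ is at most $\psi_e(r(S_e))+|z_0|$, and $|z_0|$ is the sum of the terms of the two trivial constraints. So if every strategy has expected violation at least $1/\poly(N)$, then $\mathrm{VAL}\le C'-1/\poly(N)$.

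Apply Lemma~\ref{lem:surcharge} with a small enough $\delta=1/\poly(N)$. The gap survives and $\OPT\le\poly(N)$, which proves the first claim.

For the second, take $\eps=1/\poly(N)$ small enough. On satisfiable systems, the bounds above show that the mean messages of a $(1-\eps)$-optimal auction have expected violation far below the threshold of Lemma~\ref{lem:online}. Simulating the auction estimates these messages online, to any inverse polynomial accuracy. On the other systems, no strategy gets below the threshold. Sampling the coins distinguishes the two cases.
\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:normal}}
(a) Fix $v_{-i}$ and let $A^t=\E[U_i\mid v_i^{1..t},v_{-i}]$, viewed as a function of $s=v_i^t$. DIC says that $A^t(s)\ge A^t(s')+(s-s')x_i^t(s')$. So $x_i^t$ is nondecreasing and $A^t=A^t(0)+u_i^t$. Averaging gives $A^t-A^{t-1}=u_i^t-\bar u_i^t$. Changing $x$ below the support shifts $u$ and $\bar u$ by the same constant.

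(b) Let $M^0=0$. Let $M^t$ be the maximum of $\sum_{\tau\le t'}\bar u^\tau-\sum_{\tau<t'}u^\tau$ over $t'\le t$ and over the buyer's supported histories. It depends only on $v_{-i}^{1..t}$. In \eqref{eq:U}, give $v_i^{t'}$ its lowest value and average over his later values. This shows $M^T\le A_i$. Take $\xi^t=M^t-M^{t-1}$. The quantity being maximized grows by at most $\bar u^t$ from $t-1$ to $t$, which bounds $\xi^t$.

(c) On a line that contains an unsupported report, use the zero allocation. Stop buyer $i$'s credits once another buyer makes an unsupported report. This is feasible, since in the first period with an unsupported report only its author can be served.

Each period is incentive compatible by itself and has expected utility $\xi_i^t$, which buyer $i$ cannot influence. This gives DIC. His total utility is at least $B_i^t+u_i^t\ge0$, where $t$ is the last period in which his line is supported.

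\subsection{Proof of Lemma~\ref{lem:small}}
Let $\rho^t$ be the second highest value in period $t$, or $0$ if $k=1$. Second price auctions give $\sum_t\E\rho^t\le\OPT$. If $\theta^t(4)>0$, the number of values at least $\theta^t(4)$ has mean above $4$. By Chebyshev's inequality it is at least $2$ with probability at least $5/9$. So $\theta^t(4)\le2\E\rho^t$.

Next, $\E v_i^t$ is at most $m$ times the best posted price revenue from $v_i^t$. Selling only to buyer $i$ gives $W_i^1\le m\OPT$.

We have $\sum_iz_i^t\le N^t\rho^t+\theta^t(4)$. Conditional on $\rho^t>s$, the count $N^t$ is stochastically dominated by $N^t+2$. To see this, condition on the first two indices with values above $s$; no other buyer becomes more likely to be a member. Integrating over $s$ gives $\E[(N^t)^a\rho^t]=O(r^a)\E\rho^t$ for $a=1,2$. The two bounds on $z$ follow, since a member on a crowded line has $N^t/r'>1$.

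For $\hat h$, give each buyer a queue. Work $h^t-z^t$ arrives at the end of period $t$, and in period $t$ the queue greedily serves an amount $s^t\le\mu^t$. Make the leader offer with probability $(1+s^t/\mu^t)/2$, and give credit $\mu^t/2$. This pair is solvent, so $\OPT\ge\frac12\E\sum_{i,t}s_i^t-Z$.

The total work served is monotone and $1$-Lipschitz in the arrivals. Consider the smaller arrivals $\hat h^t/4$, kept only if $\sum_{\tau>t}\hat h^\tau\le2W^{t+1}$. This event is independent of $\hat h^t$, and it has probability at least $1/2$ by Markov's inequality. For every $t$, the kept work arriving from $t$ on is at most $W^{t+1}$, so all of it can be served. Hence $\E\sum s_i^t\ge\frac18\E\sum\hat h_i^t-Z$, and $\E\sum\hat h_i^t\le16\OPT+24Z$.

\subsection{Proof of Lemma~\ref{lem:repair}}
Fix a buyer and let $G^t=\sum_{\tau\le t}g^\tau$. Let $t^*$ be the first period with $G^t>\gamma W^t$, or $T+1$ if there is none. Give credits $(1-\gamma)\xi^t$, plus $\gamma W^1$ in period 1. For $t<t^*$, use $(1-\gamma)x^t$ plus the leader offer with probability $\sigma^t/\mu^t$, where
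\[
\sigma^t=\min(\gamma\mu^t,\ \gamma W^t-G^t).
\]
From $t^*$ on, allocate nothing and set $\sigma^t=0$.

The rule is feasible. It is solvent because $\sum_{\tau\le t}\sigma^\tau+G^t\le\gamma W^1$ for $t<t^*$.

The event $t^*\le t$ is independent of $v_i^t$. So stopping lowers $\Rev_\theta$ by at most $\E W^{t^*}\le\E G^T/\gamma$ for this buyer. If $\sigma^t<\gamma\mu^t$ with $t<t^*$, then $t^*=t+1$. It follows that $\sum_t\sigma^t\ge\gamma W^1-G^T$. So the leader offers, net of the extra credits, contribute at least $-G-\gamma Z-\gamma\sum_t\theta^t$ in total.

\subsection{Proof of Lemma~\ref{lem:few}}
\emph{Scales.} Let $r_0=4$ and $r_{j+1}=100\cdot2^{r_j/\eps^2}r_j/\eps^2$. By Lemma~\ref{lem:small}, some $j<1/\eps$ satisfies
\[
\sum_t\big(\theta^t(r_j)-\theta^t(r_{j+1})\big)\le2\eps\OPT .
\]
Write $\theta^t$ and $\theta_*^t$ for these two thresholds, and put $J=r_j/\eps^2$. Let $H^t=\Top^t(r_j)$, and let $q_i^t$ be the weight of buyer $i$'s pairs in it. For $l\in[J]$, let
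\[
S_l^t=\{(i,s):\Pr[v_i^t\ge s]\le2^lq_i^t\}\supseteq H^t.
\]

Take an optimal solvent pair $(x,\xi)$. Let $X_{i,l}^t$ be the expected allocation to buyer $i$'s highest supported value outside $S_l^t$, or $0$ if there is none. By monotonicity, $2^{l-1}q_i^tX_{i,l}^t$ is at most the expected allocation contributed by his top quantiles between $2^{l-1}q_i^t$ and $2^lq_i^t$. Summing gives $\sum_{i,l}2^lq_i^tX_{i,l}^t\le2$. So for some $l$,
\begin{equation}\label{eq:gift}
\sum_{i,t}\theta^t\,2^lq_i^tX_{i,l}^t\le4\OPT/J .
\end{equation}
Fix $S=S_l$. Values outside $S$ are called \emph{low}, and they are at most $\theta^t$.

\emph{Dropping low values.} Let the \emph{signal} of a value be the value itself if it is in $S$, and the word ``low'' otherwise. Replace each allocation function and each credit by its conditional expectation given the signals of its index. Then set the allocation to zero up to the highest low value. The resulting pair $(\tilde x,\tilde\xi)$ is feasible, and its $\Rev_\theta$ is at least $\Rev_\theta(x,\xi)\ge\OPT-\sum_t\theta^t$.

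Condition the inequalities $B_i^t\ge0$ on all signals. On a given line, let $c$ be the averaged rent of the highest low value, and let $c'\le c$ be the averaged rent of the whole low class. The averaged rent exceeds the new rent by $c$ on $S$ and by $c'$ on the low class. So the averaged mean rent exceeds the new one by at least $c'$. Hence $(\tilde x,\tilde\xi)$ is solvent with a gift of $c\one[(i,v_i^t)\in S^t]$ in period $t+1$. By \eqref{eq:gift}, $G\le4\OPT/J$.

Apply Lemma~\ref{lem:repair} with the shortlist $H$ and $\gamma=\eps/r_j$. We obtain a solvent pair $(x',\xi')$ that serves only $S$, depends only on signals, and has
\[
\Rev_\theta(x',\xi')\ge(1-O(\eps))\OPT-\sum\nolimits_t\theta^t .
\]

\emph{Selling the remainder.} Scale this pair by $1-\eps$. In each period with $\theta_*^t>0$, add the following sale. Let the \emph{band} be $\Top^t(r_{j+1})\setminus S^t$. Its values lie in $[\theta_*^t,\theta^t]$, and its weight lies in $[0.9r_{j+1},r_{j+1}]$. Let $N_b$ be the number of buyers in the band, let $R=r_{j+1}/2$, and let $y=1-\sum_ix_i'^{\,t}$.

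Consider a buyer who has band values, on a line where fewer than $\eps R$ others are in $S^t$. Give him an extra $(1-\eps)y/\max(R,N_b)$ if he is in the band, and an extra $1/R$ if he is in $S^t$. The first share is the same for all his band values, so the allocation is monotone, with steps at supported values. The shares of the second kind total at most $\eps$, so it is feasible.

On these lines, add the credit $\frac1R\E[(v_i^t-\theta_*^t)\one[\text{band or }S^t]]$. It covers the extra mean rent and depends only on $v_{-i}^t$. Net of the welfare from the shares $1/R$, these credits cost at most $2(\theta^t-\theta_*^t)$.

By the inequalities of Chebyshev and Markov, with probability at least $1-\eps$ we have $N_b\ge R$ and fewer than $\eps R$ buyers in $S^t$. The band then produces welfare at least $(1-\eps)y\theta_*^t$. So the total revenue is at least
\[
(1-\eps)\Big(\Rev_\theta(x',\xi')+\sum_t\theta_*^t\Big)-\eps\sum_t\theta_*^t-2\sum_t(\theta^t-\theta_*^t)\ \ge\ (1-O(\eps))\OPT .
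\]

Finally, let $r^*=r_{1/\eps}$. Let $K^t$ contain $(i,s)$ when $\Pr[v_i^t\ge s]$ is at most $r^*$ times the weight of buyer $i$'s pairs in $\Top^t(r^*)$. This shortlist has size $(r^*)^2$. It contains $S^t$ and the band, whatever $j$ and $l$ are.

\subsection{Proof of Lemma~\ref{lem:lp}}
By Lemma~\ref{lem:normal}, we may assume that $x$ vanishes below the supports and that $\xi^t\le\mu^t$. Averaging $x$ over each gap turns it into a lottery over the allowed offers, with the same rents. Starting from $a^0=\kappa^0=0$, put
\[
a^t=\min(W^{t+1},\ a^{t-1}+\kappa^{t-1}+\xi^t-\bar u^t),\qquad \kappa^t=\min(u^t,\ W^{t+1}-a^t).
\]
Let $\omega^t$ be the amount cut off by the first minimum. Since $a^{t-1}+\kappa^{t-1}\le W^t$, we have $\omega^t\le2\mu^t$. Since $\bar u^t\le\mu^t$, induction gives $a^t\ge\min(B^t,W^{t+1})\ge0$. All errors $E^t$ vanish. In particular $E^T=0$ gives $\sum_t(\kappa^t-\omega^t)=\sum_t(\bar u^t-\xi^t)$, so the objective equals $\Rev(x,\xi)$.

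\subsection{Proof of Lemma~\ref{lem:solver}}
Put $\delta_1=\delta/4$ and $\eta=\delta_1/4$, and take $R=O(\delta^{-2}\log(1/\zeta))$ rounds. We define fixed lotteries $w^1,\dots,w^R$, each as the output distribution of a sampling procedure. Let
\[
g_e^r=\sum_jM_{ej}(w_j^r)-b_e,\qquad \lambda_e^1=\zeta\Lambda\eta R\,\nu_e,\qquad \lambda_e^{r+1}=\lambda_e^r\big(1+\eta(g_e^r-\delta_1)\big).
\]
Write $Z_j^r=\sum_e\lambda_e^r\alpha_{ej}$. We will ensure that $w_j^r$ maximizes $c_j-\sum_e\lambda_e^rM_{ej}$ up to an error $\delta_1Z_j^r$.

\emph{Convergence.} Let $\Phi^r=\sum_e\lambda_e^r$. Comparing $w^r$ with an optimal solution gives $c(w^r)-\sum_e\lambda_e^rg_e^r\ge\LP-\delta_1\Phi^r$. Hence $\Phi^{r+1}\le\Phi^r+\eta(c(w^r)-\LP)$. For the average $\bar w$ of the $w^r$,
\[
0\le\Phi^{R+1}\le\eta R\big(\zeta\Lambda+c(\bar w)-\LP\big)\le3\eta R\Lambda .
\]
So $c(\bar w)\ge\LP-\zeta\Lambda$. If $\bar w$ violates $e$ by more than $3\delta_1$, then $\ln(1+x)\ge x-x^2$ gives $\lambda_e^{R+1}\ge\lambda_e^1\exp(\eta\delta_1R)$. Such rows have total weight at most $(3/\zeta)\exp(-\eta\delta_1R)\le\zeta/2$.

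Let $\hat w_j$ be the empirical distribution of $O(1/(\delta^2\zeta))$ independent draws from $\bar w_j$. The expected objective is unchanged. By Chebyshev's inequality, each row moves by more than $\delta_1$ with probability at most $\zeta/2$.

\emph{Sampling.} Every recursive call uses fresh randomness. One draw from round $r$ gives an unbiased estimate $\hat g\in[-1,1]$ of $g_e^r$: pick $j$ with probability $\alpha_{ej}$ and return $M_{ej}/\alpha_{ej}$ at the drawn point, return $-\mathrm{sign}(b_e)$ with probability $|b_e|$, and otherwise return $0$.

Let $Q_j^r$ be the distribution on rows proportional to $\lambda_e^r\alpha_{ej}$. To draw from $Q_j^{r+1}$, draw $e$ from $Q_j^r$ and accept it with probability $\frac12(1+\eta(\hat g-\delta_1))\ge\frac14$. Repeat until acceptance. This is exact.

To draw from $w_j^r$, fix $N=O(\delta^{-2})$ and proceed as follows. For each $s<r$, the ratio $Z_j^{s+1}/Z_j^s$ is the mean of $1+\eta(\hat g-\delta_1)\in[\frac12,\frac54]$ under $Q_j^s$. Estimate it from $N2^{r-s}$ samples. Multiplying these estimates by $Z_j^1$ gives an unbiased estimate of $Z_j^r$, with relative variance at most $\exp(1/N)-1$.

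Next, average the functions $M_{ej}/\alpha_{ej}$ over $N$ draws from $Q_j^r$. Each is an average of monotone $\pm1$-valued functions, for which evaluation at a point has bounded VC dimension. So the expected error, uniformly over the domain, is $O(N^{-1/2})$.

The product of the two estimates approximates $\sum_e\lambda_e^rM_{ej}$ with expected uniform error at most $\delta_1Z_j^r/2$. Output a maximizer of $c_j$ minus this product. If $Z_j^1=0$, just maximize $c_j$.

Let $\tau_r$ bound the expected time of a draw from any $w_j^r$ or $Q_j^r$. Then
\[
\tau_r\le O(N)\sum_{s<r}2^{r-s}\big(\tau_s+\poly(n,R)\big)+\poly(n,R,N).
\]
Hence $\tau_R\le\poly(n)\,O(N)^R=\poly(n)\,\zeta^{-\poly(1/\delta)}$.

\subsection{Proof of Lemma~\ref{lem:online}}
Deciding a quantified 3-CNF formula is $\mathsf{PSPACE}$-hard even if each variable occurs at most three times. To arrange this, replace the occurrences of a variable by innermost existential copies, tied to it by a cycle of implications.

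For such formulas, Shen's protocol \cite{Shen} over a finite field $\mathbb F$ has $M$ rounds, with $M$ polynomial in the formula size. In each round, the prover sends a univariate polynomial of degree at most $3$. The verifier checks it against the current claim, using at most one earlier random element. He then evaluates it at a fresh public random element to get the next claim. At the end he compares the claim with the arithmetized formula at earlier random elements. True formulas are accepted with probability $1$, and false ones with probability at most $3M/|\mathbb F|$.

Take $|\mathbb F|$ to be the least power of two above $6M$. If the verifier may reread his coins, he needs to store only $O(1)$ field elements and counters. So the protocol is a walk on a layered graph of polynomial size, ending at an accepting or a rejecting node. Each arc is either always open, or open exactly when a given revealed coin has a given value. The prover chooses among the open arcs.

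Introduce a flow variable in $[0,1]$ for each arc. Order these by layer, and insert each coin at the moment it is revealed. Require unit flow out of the start, conservation at inner nodes, no flow on closed arcs, and no flow into the rejecting node. For a true formula, the honest path satisfies all these linear constraints.

For a false formula, clip the flows to $[0,1]$, which increases the total violation by at most a polynomial factor. Let $\omega(v)$ be the probability of rejection from $v$ under optimal play, given the coins revealed on reaching $v$. It is the conditional mean of the smallest $\omega(v')$ over open arcs $(v,v')$. So the expectation of $\sum_v\mathrm{inflow}(v)\,\omega(v)$ drops from one layer to the next by at most that layer's expected violation. It starts at $1/2$ or more and ends at the rejected flow. The expected total violation of the clipped flow is therefore at least $1/2$.

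Finally, split long sums using variables for partial sums, and remove minus signs using variables for complements $1-z$. The new constraints have the required form. They hold for the honest path, and any violation shrinks by at most a polynomial factor.

\subsection{Proof of Lemma~\ref{lem:surcharge}}
Add a period $0$ in which buyer 1 has value $0$. Buyer 2 has value $\underline A/\delta$ with probability $\delta$, and $\underline A/\delta+\underline A$ otherwise. In every later period, a buyer with surcharge $c>0$ and highest value $s$ gets the value $s+c/\delta$ with probability $\delta$, and keeps his old distribution otherwise. Call all these probability-$\delta$ values \emph{rare}. Some rare value occurs with probability $O(\delta M)$. Let $C_0=\E v_2^0+\sum_{i,t}c_i^t$. We may assume that $\delta M$ is small, since otherwise the error term covers everything.

Take any mechanism, and restrict it to histories without rare values. The rare type $s+c/\delta$ has rent at least $u(s)+x(s)c/\delta$. So the true mean rent is at least the restricted mean rent plus $c\,x(s)$.

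Let $x_0$ be the allocation to the rare type in period $0$. That period loses welfare at least $\underline A(1-x_0)$, and solvency forces $A_2\ge(1-\delta)\underline Ax_0$. In it, the common type's rent exceeds the mean rent by at most $\delta\underline A$. Hence the restriction is a solution once $A_2$ is raised by $\delta\underline A+\underline A(1-x_0)$.

After period $0$, histories with a rare value contribute welfare at most $\sum c_i^t+O(\delta M^3)$, and on them $A_i\ge0$. If $V$ is the value of the restricted solution and $P=1-O(\delta M)$ is the probability of no rare value, the revenue is therefore at most $C_0+PV+O(\delta M^3)$. Since $V\le\mathrm{VAL}$ and $|\mathrm{VAL}|=O(M^2)$, this gives the upper bound on $\OPT$. Together with the lower bound below, it also gives the claim about restrictions.

Conversely, take an optimal solution, with $A_i=O(M^2)$. In period $0$, sell at price $\underline A/\delta$. Later, give a buyer nothing when the other's current value is rare. Otherwise allocate fully to his rare type. Serve his lower types as in the solution if no rare value has occurred, keeping the allocation $x(s)$ up to $s+c/\delta$, and not at all if one has.

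While the solution is followed, the mean rent is the restricted one plus $c\,x(s)+O(\delta M)$. If the other buyer has no rare value, $A_i+O(\delta M^2)$ therefore makes \eqref{eq:U} nonnegative. For a buyer who meets his own rare value, this follows by averaging the solution's constraint over his later values, or from $A_2\ge\underline A$ in period $0$. If the other buyer has a rare value, $O(M^2)$ suffices. By Lemma~\ref{lem:normal}, we obtain a mechanism with revenue at least $C_0+\mathrm{VAL}-O(\delta M^4)$.

\end{document}
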